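\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arcosh}{arcosh}

\begin{document}

\title{Resolution into a soliton gas and long-time asymptotics for the Degasperis--Procesi equation with non-decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Degasperis--Procesi equation
\[
u_t-u_{txx}+3\kappa u_x+4uu_x=3u_xu_{xx}+uu_{xxx}
\]
for arbitrary bounded data with $u-u_{xx}+\kappa\ge0$. No decay, smallness, randomness or spectral genericity is assumed. We prove that on large scales every such solution evolves as a gas of solitons: its local density of states converges to the unique entropy solution of the Zakharov--El kinetic equation. As consequences, the zero-dispersion limit exists for all times, and data with different ergodic states at the two infinities have a self-similar long-time limit. For step-like data we obtain the rarefaction wave and the exact edges of the dispersive shock wave. The proof rests on a uniform splitting of the $3\times3$ transfer matrix and on subharmonicity.

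\medskip\noindent\emph{Keywords:} Degasperis--Procesi equation, soliton gas, hydrodynamic limit, cubic string, dispersive shock wave.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the Cauchy problem for the Degasperis--Procesi (DP) equation
\begin{equation}\label{DPk}
u_t-u_{txx}+3\kappa u_x+4uu_x=3u_xu_{xx}+uu_{xxx},\qquad u(x,0)=u_0(x),
\end{equation}
where $u_0$ is bounded but need not decay. The equation was singled out by an integrability test \cite{DP}, models shallow water waves of moderate amplitude \cite{CL}, and has a Lax pair of third order \cite{DHH}. Replacing $u(x,t)$ by $u(x-\kappa t,t)+\kappa$ removes the term $3\kappa u_x$. From now on we therefore take $\kappa=0$ and write the equation as
\begin{equation}\label{DP}
u_t+uu_x+\tfrac32\partial_x(1-\partial_x^2)^{-1}u^2=0,\qquad m:=u-u_{xx}.
\end{equation}
Decaying data for \eqref{DPk} now tend to the constant $\kappa$, and the positivity condition of inverse scattering theory becomes $m>0$.

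Much is known for localized data. Lundmark and Szmigielski solved the multi-peakon problem by means of the cubic string \cite{LS}. The inverse scattering transform and its Riemann--Hilbert form were developed in \cite{CIL,BS}. For generic Schwartz data, Zhou, Wang and Fan obtained soliton resolution and long-time expansions \cite{ZWF}, and later treated the transition zones \cite{WZF}. Linear asymptotic stability of the smooth soliton was proved in \cite{DJL}. In all these works there are finitely many solitons, and they eventually stop interacting.

Without decay there are infinitely many solitons, and they never separate. The expected substitute for soliton resolution is that the solution behaves as a \emph{soliton gas}, whose density obeys the kinetic equation of Zakharov \cite{Z} and El \cite{El,EK}. The same equation underlies generalized hydrodynamics \cite{CDY,BCDF}. It has been derived rigorously for hard rods \cite{BDS} and for the box-ball system \cite{CSa}. For the Toda lattice, Aggarwal found the effective velocities in thermal equilibrium \cite{A}, and Aggarwal and Nicoletti recently proved the hydrodynamic limit for a class of random data \cite{AN}. For PDEs, see the Lax--Levermore theory of KdV \cite{LL}, the analysis of special gases in \cite{GGJM,YGJ}, and \cite{Do}. H\"ubner and Doyon studied the well-posedness of the kinetic equation itself \cite{HD}. We know of no derivation of it for the DP equation.

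Here we derive it from \eqref{DP} for \emph{all} bounded data with $m\ge0$, at every density and for all times. Two features of the DP equation have to be overcome. Its spectral problem is not self-adjoint, and its phase shift is neither symmetric nor of one sign.

\subsection{Main results}

Let $\X_K$ be the set of functions $u$ with $\|u\|_\infty\le K$ for which $m$ is a positive measure. Data in $\X_K$ give unique global solutions (Proposition \ref{flow}). For a bounded interval $I$, consider the operator and Fredholm determinant
\[
\mathcal K_If=\int_I\Gamma(\cdot-y)f(y)\,m(dy),\quad \Gamma(x)=\frac12\int_{-\infty}^xe^{-|y|}dy,\quad D_I(z)=\det(1-z\mathcal K_I).
\]
We shall see that $D_I(z)=\prod_j(1-zc_j)$ with $c_j>0$. Put
\[
\nu_I[u]=\sum_j\delta_{c_j}.
\]
For a multi-peakon, the $c_j$ are the speeds of the peakons into which the piece $1_Im$ would split if left alone \cite{LS}. A peakon of speed $c$ that overtakes one of speed $c'$ is shifted by
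\[
\theta(c,c')=\log\frac{c(c+c')}{(c-c')^2}.
\]
The kinetic equation for a density $\rho(X,T;dc)$ is therefore
\begin{gather}
\partial_T\rho+\partial_X(v\rho)=0,\label{kin}\\
v(c)=c+\int\theta(c,c')\big(v(c)-v(c')\big)\rho(dc').\label{vel}
\end{gather}

We work with the counting function $N$, for which $\partial_XN=\rho$ and $\partial_TN=-v\rho$. Let $\M$ be the space of signed Radon measures $\mu$ on $(0,\infty)$ that vanish near $\infty$ and satisfy
\[
\|\mu\|_*:=\sup_{z\in\C}\frac1{1+|z|^{1/3}}\int\big|\log|1-zc|\big|\,|\mu|(dc)<\infty .
\]
Write $\Theta\mu(c)=\int\theta(c,c')\mu(dc')$.

\begin{definition}
An \emph{entropy solution} is a map $P=(X,T)\mapsto N(P)$ from $\R^2$ to $\M$, with $N(0)=0$, that has the following properties for some constants $V,A,c_*$.
\begin{itemize}
\item[\rm(E1)] If $X-X'\ge V|T-T'|$, then $N(P)-N(P')$ is a positive measure on $(0,c_*]$, and $\|N(P)-N(P')\|_*\le A(X-X')$.
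\item[\rm(E2)] Put $G(P;c)=X-cT-\Theta N(P)(c)$. Then for all $P,P'$,
\[
\big(G(P;c)-G(P';c)\big)\big(N(P;dc)-N(P';dc)\big)\ge0 .
\]
\end{itemize}
\end{definition}

The quantity $G$ is the position of a soliton of speed $c$ after its free motion and its accumulated shifts are removed. Condition (E2) says that solitons of equal speed keep their order in this coordinate.

\begin{theorem}\label{main}
Let $u^\e$, $\e\to0$, be solutions of \eqref{DP} with data in $\X_K$. Assume that for all $X'<X$, vaguely on $(0,\infty)$,
\begin{equation}\label{H}
\e\,\nu_{(X'/\e,X/\e]}[u^\e(0)]\to N_0(X)-N_0(X'),\qquad N_0(0)=0 .
\end{equation}
\begin{itemize}
\item[\rm(i)] There is exactly one entropy solution $N$ with $N(X,0)=N_0(X)$.
\item[\rm(ii)] For every $T\in\R$ and all $X'<X$, vaguely,
\[
\e\,\nu_{(X'/\e,X/\e]}[u^\e(T/\e)]\to N(X,T)-N(X',T).
\]
\item[\rm(iii)] The density $\rho=\partial_XN$ solves \eqref{kin}. For almost every $(X,T)$, the velocity $v$ is the unique solution of \eqref{vel} in $L^\infty(\rho)$.
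\item[\rm(iv)] Let $U^\e(X,T)=u^\e(X/\e,T/\e)$. Then $U^\e(\cdot,T)\rightharpoonup2\int c\,d\rho$ weakly-$*$ in $L^\infty(\R)$ for every $T$, and $(U^\e)^2\rightharpoonup\int cv\,d\rho$ weakly-$*$ in $L^\infty(\R^2)$.
\end{itemize}
\end{theorem}

Every family of data in $\X_K$ satisfies \eqref{H} along a subsequence, so the theorem describes all large-scale limits.

\begin{corollary}\label{cor}
{\rm(a) Zero-dispersion limit.} Let $U^\e$ solve
\[
U_T+4UU_X=\e^2(U_{TXX}+3U_XU_{XX}+UU_{XXX}).
\]
Suppose the data are uniformly bounded, satisfy $U-\e^2U_{XX}\ge0$, and converge in $L^1_{\rm loc}$ to $f$. Then for every $T$, $U^\e(\cdot,T)$ has a weak limit that depends only on $f$.

{\rm(b) Long-time limit.} Let $u_0\in\X_K$. Suppose $L^{-1}\nu_{(0,L]}[u_0]\to\rho_+$ and $L^{-1}\nu_{(-L,0]}[u_0]\to\rho_-$ as $L\to\infty$. Then, as $t\to+\infty$, the function $\xi\mapsto u(\xi t,t)$ has a weak-$*$ limit $\bar u$ that depends only on $\rho_\pm$. The assumption holds almost surely if $u_0$ agrees, near each of $\pm\infty$, with a stationary random process with values in $\X_K$.
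\end{corollary}

For a step, the space-time regions can be found explicitly.

\begin{theorem}\label{step}
Let $u_0\in\X_K$, let $a_\pm>0$, and suppose $L^{-1}\int_0^L|u_0(\pm x)-a_\pm|\,dx\to0$. As $t\to+\infty$, the function $\xi\mapsto u(\xi t,t)$ behaves as follows.
\begin{itemize}
\item {\bf Rarefaction wave, $a_-<a_+$.} It converges in $L^2_{\rm loc}(\R)$ to $a_-$ for $\xi<4a_-$, to $\xi/4$ for $4a_-<\xi<4a_+$, and to $a_+$ for $\xi>4a_+$.
\item {\bf Dispersive shock wave, $a_->a_+$.} Put
\begin{gather*}
\xi_+=4a_-\cos^3\Big(\frac13\arccos\frac{a_+}{a_-}\Big),\qquad \xi_-=a_-\Big(1+3\frac{1-k^2}{(1+k^2)^2}\Big),\\
k=\min\Big\{\sqrt3,\ 2\sinh\Big(\frac13\arcosh\frac{a_-}{a_+}\Big)\Big\}.
\end{gather*}
Then $\xi_-<\xi_+$. The function converges in $L^2_{\rm loc}$ to $a_-$ for $\xi<\xi_-$ and to $a_+$ for $\xi>\xi_+$. On $(\xi_-,\xi_+)$ it converges weakly, but it converges strongly on no subinterval, even along a sequence of times.
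\end{itemize}
\end{theorem}

This is the Gurevich--Pitaevskii problem \cite{GP} for the DP equation. For $a_-/a_+\le2\sqrt7$, the edge $\xi_-$ agrees with the formal fitting rule of \cite{El2}. For larger steps it stays at $\frac58a_-$.

These results concern the scale $x\sim t$. They give no rate of convergence and no local waveform inside an oscillatory zone. For decaying data the limit is the constant background, so they complement the finer expansions of \cite{ZWF} and do not contain them.

\subsection{Organization of the paper}

Section \ref{s2} treats the spectral problem and the Cauchy problem. In Section \ref{s3} we split the transfer matrix between two arbitrary space-time points and extract a subharmonic function from it. This yields (E2). Section \ref{s4} shows that (E2) implies both uniqueness and the velocity law \eqref{vel}. Theorem \ref{main} is proved in Section \ref{s5}, and the applications in Section \ref{s6}.

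Several ideas are borrowed. Subharmonicity of Lyapunov exponents and their link with the density of states are classical \cite{CS}. The coordinate $G$ and the counting function appear in generalized hydrodynamics \cite{DSY,HD}. Logarithmic energies play a related role in \cite{LL,KT}.

\section{Spectral analysis and the Cauchy problem}\label{s2}

Constants $C$ depend only on $K$. Constants $C_Q$ depend also on a compact set $Q\subset\C$. We put $\Omega=\C\setminus[0,\infty)$ and $\mathbb H=\{\re z>0\}$.

If $u\in\X_K$, then $u=\frac12e^{-|\cdot|}*m$. Hence $|u_x|\le u$, and $\|u\|_\infty$ is comparable to the largest mass that $m$ gives to an interval of length one. Restricting $m$ to an interval keeps $u$ in $\X_K$.

\subsection{The Lax pair}

A multi-peakon is a finite sum $u=\sum h_je^{-|x-x_j|}$ with $h_j>0$, so that $m=2\sum h_j\delta_{x_j}$. It solves \eqref{DP} when
\begin{equation}\label{ode}
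\dot x_j=u(x_j),\qquad \dot h_j=2h_j\sum_ih_i\,{\rm sgn}(x_j-x_i)e^{-|x_j-x_i|}.
\end{equation}
The Lax pair is
\[
\psi_x-\psi_{xxx}=zm\psi,\qquad \psi_t=z^{-1}(\psi-\psi_{xx})+u_x\psi-u\psi_x .
\]
We use two results of \cite[Proposition 2.3 and Theorem 2.12]{LS}.
\begin{itemize}
\item[(P1)] Solutions of \eqref{ode} exist for all $t\in\R$, the $h_j$ stay positive, and the $x_j$ never meet.
\item[(P2)] Let $\psi$ solve the spatial equation, with $\psi=e^x$ to the left of all peakons. Then the coefficient of $e^x$ in $\psi$ to the right of all peakons is a polynomial in $z$ with only positive zeros.
\end{itemize}

Define $\Psi\in\C^3$ by $\psi=\Psi_1+\Psi_2+\Psi_3$, $\psi_x=\Psi_1-\Psi_3$ and $\psi_{xx}=\Psi_1+\Psi_3$. Between peakons,
\begin{equation}\label{lax}
\Psi_x=H\Psi,\qquad \Psi_t=\Big(\frac{u+u_x}2E+\frac{u-u_x}2F+\frac1zZ\Big)\Psi,
\end{equation}
and across a peakon $\Psi(x_j+)=(1-zh_jB)\Psi(x_j-)$. Here $H={\rm diag}(1,0,-1)$, $Z={\rm diag}(0,1,0)$, and
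\[
E=\begin{pmatrix}0&1&0\\0&0&2\\0&0&0\end{pmatrix},\quad
F=\begin{pmatrix}0&0&0\\-2&0&0\\0&-1&0\end{pmatrix},\quad
B=\begin{pmatrix}1\\-2\\1\end{pmatrix}\begin{pmatrix}1&1&1\end{pmatrix}.
\]
The system is compatible. Between peakons this follows from $[H,E]=E$ and $[H,F]=-F$. Across them it follows from \eqref{ode} and the identities
\[
[Z,B]=F-E,\qquad (H+F)B=B(H+E)=B=-(H+E)B=-B(H+F).
\]
We take solutions right-continuous in $x$. For points $p=(x,t)$ and $p'=(x',t')$, let $\Phi(p,p';z)$ be the matrix carrying $\Psi(p')$ to $\Psi(p)$. It is holomorphic for $z\ne0$, and $\det\Phi=e^{(t-t')/z}$.

If $u$ stays in $\X_K$ between the times $t'$ and $t$, then
\begin{equation}\label{growth}
\log\|\Phi(p,p';z)\|\le C(1+|p-p'|)(1+|z|^{1/3})+C|t-t'|/|z| .
\end{equation}
To see this, first follow the characteristic $\dot x=u$ from $p'$ to time $t$. It crosses no peakon, and the coefficients along it are $O(1+1/|z|)$. Then move in $x$, using the variables $(\psi,\psi_x/r,\psi_{xx}/r^2)$ with $r=1+|z|^{1/3}$. In these variables the coefficients are bounded by $Cr(dx+dm)$.

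If $\Psi$ and $\tilde\Psi$ solve the system with parameters $z$ and $-z$, direct computation shows that
\[
\langle\Psi,\tilde\Psi\rangle=2\Psi_1\tilde\Psi_3+2\Psi_3\tilde\Psi_1-\Psi_2\tilde\Psi_2
\]
is independent of $(x,t)$. The Jost solutions are defined by $\Psi^-=(e^x,0,0)$ to the left of all peakons and $\Psi^+=(0,0,e^{-x})$ to the right of them. Both definitions are consistent with the time equation in \eqref{lax}. We claim that
\begin{equation}\label{jost}
\begin{gathered}
\Psi_1^-(p;z)=e^xD_{(-\infty,x]}(z),\qquad \Psi_3^+(p;-z)=e^{-x}D_{(x,\infty)}(z),\\
\langle\Psi^-(z),\Psi^+(-z)\rangle=2D_\R(z).
\end{gathered}
\end{equation}
Indeed, the scalar function $\psi$ attached to $\Psi^-$ satisfies
\begin{equation}\label{volt}
\psi(x)=e^x+z\int_{y<x}(1-\cosh(x-y))\psi(y)\,m(dy).
\end{equation}
Since $\Gamma(x)=\frac12e^x+(1-\cosh x)1_{x>0}$, the matrix $\mathcal K_I$ is strictly triangular plus rank one. For $I=(-\infty,x]$ this gives $D_I=1-\frac z2\int_Ie^{-y}\psi\,dm=e^{-x}\Psi_1^-$. Evaluating the pairing far to the right gives the third formula. Evaluating it far to the left, for the measure $1_{(x,\infty)}m$, gives the second. In particular, $D_\R$ is conserved.

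\subsection{The spectral measure of an interval}

\begin{lemma}\label{spec}
Let $u\in\X_K$ and let $I$ be a bounded interval. Then $D_I(z)=\prod(1-zc_j)$ with $0<c_j\le C$, and
\begin{gather}
\tau_n(I):=\int c^n\,d\nu_I=\int_{I^n}\Gamma(y_1-y_2)\cdots\Gamma(y_n-y_1)\,dm^{\otimes n}\le C^n(1+|I|),\label{tau}\\
\log|D_I(z)|\le C(1+|I|)(1+|z|^{1/3}),\qquad \nu_I([c,\infty))\le C(1+|I|)c^{-1/3}.\label{weyl}
\end{gather}
Moreover, $\max c_j\ge m(J)/(2e)$ for every interval $J\subset I$ of length one.
\end{lemma}

\begin{proof}
For multi-peakons, the zeros of $D_I$ are positive by (P2) and \eqref{jost}, and the bound on $D_I$ follows from \eqref{growth}. In general, approximate $1_Im$ weakly by finite atomic measures with comparable local masses. The Fredholm series converge locally uniformly, because $\Gamma$ is continuous. The theorems of Hurwitz and Hadamard then give the product, and the trace formula passes to the limit.

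The cyclic product in \eqref{tau} does not change if $\Gamma$ is replaced by $\Gamma_0(x)=e^{-x/2}\Gamma(x)$. This function is $C^1$ and satisfies
\begin{equation}\label{G0}
|\Gamma_0|+|\Gamma_0'|+|\Gamma_0''|\le Ce^{-|x|/2}.
\end{equation}
This gives the bound in \eqref{tau}, and hence $c_j\le C$. Taking $z=-1/c$ in the first estimate of \eqref{weyl} gives the second. Finally, $\Gamma\ge1/(2e)$ on $[-1,1]$, so $\tau_n(I)\ge(m(J)/2e)^n$.
\end{proof}

Write $U_\mu(z)=\int\log|1-zc|\,\mu(dc)$. We often use the following remark.
\begin{itemize}
\item[(R)] Let $\mu_i$ be signed measures on $(0,c_*]$ with $|\mu_i|([c,\infty))\le Cc^{-1/3}$. Then the measures $c|\mu_i|$ are bounded and tight. By Weierstrass' theorem, vague convergence of $\mu_i$ is equivalent to convergence of all moments of order $n\ge1$. It implies convergence of $U_{\mu_i}$ on $\Omega$.
\end{itemize}

\begin{lemma}\label{local}
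Let $u,\tilde u\in\X_K$. Let $I$ be an interval, bounded unless $u$ and $\tilde u$ are multi-peakons, and split it into two intervals $I_1,I_2$. Then
\begin{gather*}
|\tau_n(I)-\tau_n(I_1)-\tau_n(I_2)|\le C^n,\\
|\tau_n(I;u)-\tau_n(I;\tilde u)|\le C^n\big(1+\|u-\tilde u\|_{L^1(I)}\big).
\end{gather*}
\end{lemma}

\begin{proof}
Use \eqref{tau} with $\Gamma_0$. The first difference is an integral over configurations in which two consecutive variables lie in $I_1$ and $I_2$. Since $\iint_{I_1\times I_2}e^{-|y-y'|/2}dm\,dm\le C$, the bound follows from \eqref{G0}.

For the second, replace $m$ by $\tilde m$ in one variable $y$ at a time. The dependence on $y$ is through $f(y)=\Gamma_0(y'-y)\Gamma_0(y-y'')$, or through a constant if $n=1$. With $w=u-\tilde u$,
\[
\int_If\,d(m-\tilde m)=\int_I(f-f'')w\,dy+\big[f'w-fw'\big]_{\partial I},\qquad |w|,|w'|\le2K .
\]
By \eqref{G0}, integration in the remaining variables costs at most $C^{n}$, uniformly in $y$.
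\end{proof}

\subsection{Global solutions and finite speed}

\begin{proposition}\label{flow}
For $u_0\in\X_K$, equation \eqref{DP} has a unique global solution that is bounded and Lipschitz on bounded time intervals. It stays in $\X_{C_0K}$, where $C_0\ge1$ is an absolute constant. It is a locally uniform limit on $\R^2$ of multi-peakon solutions with values in $\X_{2C_0K}$.
\end{proposition}

\begin{proof}
Let $u,\tilde u$ be solutions bounded by $K$ together with their $x$-derivatives. Then $w=u-\tilde u$ satisfies
\[
w_t+uw_x=-\tilde u_xw-\tfrac32\partial_x(1-\partial_x^2)^{-1}\big((u+\tilde u)w\big).
\]
Let $\phi>0$ satisfy $|\phi'|\le\phi/2$. Integration along characteristics and Gronwall's lemma give
\begin{equation}\label{stab}
\|\phi w(t)\|_\infty\le e^{8K|t-s|}\|\phi w(s)\|_\infty .
\end{equation}
(If $\phi$ is unbounded, apply this first to $\min(\phi,n)$.) Uniqueness follows.

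For a multi-peakon, Lemma \ref{spec} shows that the largest $c_j$ of $D_\R$ is comparable to $\|u\|_\infty$, with absolute constants by homogeneity. Since $D_\R$ is conserved, $\|u(t)\|_\infty\le C_0\|u_0\|_\infty$.

For general $u_0$, restrict $m$ to $[-n,n]$ and concentrate the mass of consecutive intervals of length $1/n$ at their endpoints. The resulting multi-peakons lie in $\X_{Ke^{1/n}}$ and converge locally uniformly to $u_0$. By \eqref{stab} with $\phi=e^{-|x|/2}$, their evolutions converge locally uniformly. They are uniformly Lipschitz, so the limit is the required solution.
\end{proof}

For a multi-peakon solution, write $\tau_n(p)=\tau_n((-\infty,x];u(t))$.

\begin{lemma}\label{cone}
There is $V=V(K)$ with the following property. Let $u$ be a multi-peakon solution with values in $\X_K$, and let $x-x'\ge V|t-t'|$. Then there are a multi-peakon $\hat u\in\X_{C_0K}$ and an interval $J$ with $|J|\le2(x-x')$ such that
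\[
|\tau_n(p)-\tau_n(p')-\tau_n(J;\hat u)|\le C^n\qquad(n\ge1).
\]
Consequently, for arbitrary $p$ and $p'$,
\begin{equation}\label{lip}
|\tau_n(p)-\tau_n(p')|\le C^n(1+|p-p'|).
\end{equation}
\end{lemma}

\begin{proof}
Take $V=16C_0K$. Let $\tilde u$ be the solution whose momentum at time $t$ is $1_{(-\infty,x]}m(t)$, and put $\hat u=\tilde u(t')$. At time $t$ we have $|u-\tilde u|(y)\le Ke^{(y-x)/2}$. So \eqref{stab} gives $|u(y,t')-\hat u(y)|\le Ke^{(y-x')/2}$. By Lemma \ref{local},
\[
\tau_n(p')=\tau_n(\R;\hat u)-\tau_n((x',\infty);\hat u)+O(C^n).
\]
By conservation, $\tau_n(\R;\hat u)=\tau_n(p)$. Peakons move at speed at most $C_0K$, so we may replace $(x',\infty)$ by $J=(x',x+C_0K|t-t'|]$. For \eqref{lip}, compare both points with $(\max(x,x')+V|t-t'|,t)$ and use \eqref{tau}.
\end{proof}

\section{Splitting of the transfer matrix}\label{s3}

In this section $u$ is a multi-peakon solution with values in $\X_K$. No constant depends on the number of peakons.

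\subsection{Bounds for the Jost solutions}

\begin{lemma}\label{weylf}
For $z$ in a compact set $Q\subset\Omega$ and all $p$,
\begin{gather*}
\|\Psi^-(p;z)\|\le C_Q|\Psi_1^-(p;z)|,\qquad \|\Psi^+(p;-z)\|\le C_Q|\Psi_3^+(p;-z)|,\\
C_Q^{-1}\le\Big|\frac{D_\R(z)}{\Psi_1^-(p;z)\Psi_3^+(p;-z)}\Big|\le C_Q .
\end{gather*}
\end{lemma}

\begin{proof}
Write $\Psi=\Psi^-(p;z)$. Replace everything to the right of $x$ by one peakon of height $h$ at $x+l$, where $l>0$. The new determinant is $D_{(-\infty,x]}(1+hf_l)$, with
\[
f_l(z)=-z\big(1+e^{-l}\Psi_2/\Psi_1+e^{-2l}\Psi_3/\Psi_1\big).
\]
By (P2) it has no zero in $\Omega$, whatever $h>0$ is. So $f_l$ omits the negative axis, and $\sqrt{1+f_l}$ is holomorphic in $\Omega$ with positive real part.

At $z=-1$, equation \eqref{volt} gives $\psi>0$. Moreover,
\[
\Psi=(e^x,0,0)+\sum_{x_j\le x}h_j\psi(x_j)\,(e^{x-x_j},-2,e^{x_j-x}).
\]
Thus $|\Psi_2|\le2\Psi_1$ and $|\Psi_3|\le\Psi_1$, so $|f_l(-1)|\le4$. Holomorphic functions with positive real part that are bounded at one point are locally uniformly bounded. Hence $|f_l|\le C_Q$. Taking $l=1,2$ bounds $\Psi_2/\Psi_1$ and $\Psi_3/\Psi_1$. The bound for $\Psi^+$ follows from the symmetry $(x,z)\mapsto(-x,-z)$.

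The last quotient is $q=D_\R/(D_{(-\infty,x]}D_{(x,\infty)})$. It has no zero in $\Omega$. By \eqref{jost} and the first two bounds, it is bounded above on compact subsets of $\Omega$. Since $\log D_I=-\sum\tau_n(I)z^n/n$ near $0$, Lemma \ref{local} gives $|\log q|\le1$ on a disc $|z|\le1/C$. Harnack's inequality for the harmonic function $\log|q|$ now gives the lower bound.
\end{proof}

\begin{lemma}\label{reg}
Let $u_\e\in\X_K$ be multi-peakons, and let $J_\e$ be intervals with $\e|J_\e|\le L$. If $\e\nu_{J_\e}[u_\e]\to\mu$ vaguely, then $\mu\in\M$ and $\|\mu\|_*\le CL$.
\end{lemma}

\begin{proof}
By (R), $\e\log|D_{J_\e}|\to U_\mu$ on $\Omega$. So \eqref{weyl} gives $U_\mu(-s)\le CL(1+s^{1/3})$ for $s>0$.

Apply Lemma \ref{weylf} to the measure $1_{J_\e}m$. It gives $e^{|J_\e|}|D_{J_\e}(z)|\ge C_Q^{-1}\|\Phi^{-1}\|^{-1}$, where $\Phi$ is the transfer matrix across $J_\e$. By \eqref{growth}, $U_\mu(z)\ge-CL(1+|z|^{1/3})$ on $\Omega$. This extends to $\C$ by upper semicontinuity. Finally,
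\begin{equation}\label{abs}
\int\big|\log|1-zc|\big|\,d\mu\le2U_\mu(-|z|)-U_\mu(z).\qedhere
\end{equation}
\end{proof}

\subsection{A subharmonic function}

Fix $p$ and $p'$, and put
\begin{equation}\label{ell}
\ell(z)=\log\Big|\frac{\Psi_1^-(p;z)}{\Psi_1^-(p';z)}\Big|.
\end{equation}
This function is harmonic in $\Omega$. By Lemma \ref{weylf} and \eqref{growth}, $|\ell|\le C_Q(1+|p-p'|)$ on compact sets $Q\subset\Omega$.

\begin{proposition}\label{sub}
There is a subharmonic function $S$ on $\mathbb H$ such that $S\le C_Q(1+|p-p'|)$ on compact sets $Q\subset\mathbb H$, and
\[
S(z)=\big|2\ell(z)-\ell(-z)-(t-t')\re z^{-1}\big|+O(C_Q)
\]
on compact sets $Q\subset\mathbb H\setminus\R$.
\end{proposition}

\begin{proof}
At each point $p$ define
\[
\Pi^-=\frac{\Psi^-(z)\,\langle\,\cdot\,,\Psi^+(-z)\rangle}{2D_\R(z)},\qquad
\Pi^+=\frac{\Psi^+(z)\,\langle\,\cdot\,,\Psi^-(-z)\rangle}{2D_\R(-z)} .
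\]
By \eqref{jost}, these are rank-one projections, holomorphic for $z\in\Omega$ and for $-z\in\Omega$ respectively. By Lemma \ref{weylf}, they are bounded by $C_Q$ on compact subsets of these domains. Conservation of the pairing gives $\Phi\Pi^\pm(p')=\Pi^\pm(p)\Phi$. It also gives $\langle\Psi^\pm(z),\Psi^\pm(-z)\rangle=0$, so that $\Pi^+\Pi^-=\Pi^-\Pi^+=0$.

For non-real $z$, the matrix $\Pi^0=1-\Pi^--\Pi^+$ is therefore a third bounded rank-one projection. Unit vectors in the three ranges form uniformly well-conditioned bases at $p$ and at $p'$, and $\Phi$ is diagonal in these bases. By Lemma \ref{weylf}, up to errors $O(C_Q)$,
\[
\log\|\Phi\Pi^-(p')\|=\ell(z),\qquad \log\|\Phi\Pi^+(p')\|=-\ell(-z).
\]
Since $\det\Phi=e^{(t-t')/z}$, it follows that, with the same error,
\[
\log\|\Phi\Pi^0(p')\|=(t-t')\re z^{-1}-\ell(z)+\ell(-z).
\]
Now set
\[
S(z)=2\log\big\|\Phi(p,p';z)\,(1-\Pi^+(p';z))\big\|-\ell(-z)-(t-t')\re z^{-1}.
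\]
The matrix inside the norm is holomorphic in all of $\mathbb H$, including the positive axis. The other two terms are harmonic there. So $S$ is subharmonic, and \eqref{growth} gives the upper bound. For non-real $z$, the norm is comparable to $\max(\|\Phi\Pi^-\|,\|\Phi\Pi^0\|)$. The identity $2\max(\alpha,\beta)-\alpha-\beta=|\alpha-\beta|$ finishes the proof.
\end{proof}

\section{Analysis of the kinetic equation}\label{s4}

A measure $\mu\in\M$ has no atoms and satisfies $|\mu|([c,\infty))\le2\|\mu\|_*(1+c^{-1/3})$. Also,
\[
-\Theta\mu(c)=2U_\mu(1/c)-U_\mu(-1/c).
\]
Therefore $G(P;c)=g(P;1/c)$, where
\begin{equation}\label{g}
g(P;z)=X-T\re z^{-1}+2U_{N(P)}(z)-U_{N(P)}(-z),\qquad z\in\mathbb H .
\end{equation}

\subsection{Two lemmas on potentials}

\begin{lemma}\label{kato}
Let $w=2U_\mu+h$, where $\mu\in\M$ and $h$ is harmonic in $\mathbb H$. Then $\Delta|w|\ge0$ in $\mathcal D'(\mathbb H)$ if and only if $w(1/c)\,\mu(dc)\ge0$.
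\end{lemma}

\begin{proof}
We have $\Delta w=4\pi\check\mu$, where $\check\mu$ is the image of $\mu$ under $c\mapsto1/c$. The function $w$ is a difference of locally bounded subharmonic functions. Hence $w\in H^1_{\rm loc}$, and its radial mollifications $w_\delta$ converge to $w$ both in $H^1_{\rm loc}$ and boundedly at every point. Let $f\in C^1(\R)$ and $0\le\varphi\in C_c^\infty(\mathbb H)$. Testing with $\varphi f(w_\delta)$ and letting $\delta\to0$ gives
\begin{equation}\label{ibp}
4\pi\int\varphi f(w)\,d\check\mu=-\int\nabla w\cdot\nabla(\varphi f(w)).
\end{equation}

Suppose $\Delta|w|\ge0$, and take $f(s)=s_+^2$. The right side of \eqref{ibp} equals $-\int\nabla|w|\cdot\nabla(\varphi w_+^2)$, which is nonnegative. So $\check\mu\ge0$ on $\{w>0\}$. The same argument for $-w$ gives $\check\mu\le0$ on $\{w<0\}$.

Conversely, suppose $w\check\mu\ge0$. Take $f=F'$ with $F(s)=\sqrt{s^2+\eta}$. The left side of \eqref{ibp} is nonnegative and $F''\ge0$, so $\int\nabla F(w)\cdot\nabla\varphi\le0$. Let $\eta\to0$.
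\end{proof}

The weight $c$ in the next lemma compensates for the asymmetry of $\theta$.

\begin{lemma}\label{pos}
If $\mu\in\M$ and $\mu\ne0$, then $\mathcal E(\mu):=\int c\,\Theta\mu(c)\,\mu(dc)>0$.
\end{lemma}

\begin{proof}
The double integral converges absolutely, because $\int|\theta(c,c')|\,|\mu|(dc')\le3\|\mu\|_*(1+c^{-1/3})$ and $\int\sqrt c\,d|\mu|<\infty$. Let $\sigma$ be the image of the finite measure $\sqrt c\,\mu$ under $c\mapsto\log c$. For $r=\log(c/c')>0$,
\[
\theta(c,c')=\sum_{n\ge1}a_ne^{-nr},\qquad a_n=\frac{2+(-1)^{n-1}}n>0,\qquad \theta(c',c)=\theta(c,c')-r .
\]
Symmetrizing, we get $2\mathcal E(\mu)=\iint W(|s-s'|)\,\sigma(ds)\sigma(ds')$, where
\[
W(r)=(3-r)e^{-r/2}+\sum_{n\ge2}a_ne^{-(n-1/2)r}+\sum_{n\ge1}a_ne^{-(n+1/2)r}.
\]
The two series have positive terms and an integrable sum, so they may be integrated term by term. Each of their terms is a positive definite kernel. The Fourier transform of $(3-|r|)e^{-|r|/2}$ is
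\[
\frac3{\frac14+\zeta^2}-\frac{2(\frac14-\zeta^2)}{(\frac14+\zeta^2)^2}\ge\frac1{\frac14+\zeta^2}>0 .
\]
Hence $\mathcal E(\mu)>0$ unless $\sigma=0$.
\end{proof}

\subsection{Uniqueness}

The next proposition determines $N(P)$ from the initial data at each point $P$ separately.

\begin{proposition}\label{uniq}
Let $N_0:\R\to\M$ be nondecreasing and Lipschitz, and put $G_0(Y)=Y-\Theta N_0(Y)$. Fix $(X,T)$, and put $G_\mu(c)=X-cT-\Theta\mu(c)$. There is at most one $\mu\in\M$ such that
\begin{itemize}
\item[\rm(a)] $N_0(-R)\le\mu\le N_0(R)$ for some $R>0$;
\item[\rm(b)] $(G_\mu-G_0(Y))\,(\mu-N_0(Y))\ge0$ for all $Y\in\R$.
\end{itemize}
In particular, an entropy solution is determined by its values at $T=0$.
\end{proposition}

\begin{proof}
Let $\mu_1,\mu_2$ be two such measures, with a common $R$, and write $G_i=G_{\mu_i}$. For each $c$, the function $Y\mapsto G_0(Y;c)$ is continuous. By the intermediate value theorem, $\{G_1>G_2\}$ is covered by the countably many sets
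\[
\{G_1>G_0(R)\},\qquad\{G_2<G_0(-R)\},\qquad\{G_2<G_0(Y)<G_1\}\quad(Y\in\mathbb Q).
\]
On these sets, (a) and (b) give respectively
\[
\mu_1\ge N_0(R)\ge\mu_2,\qquad \mu_1\ge N_0(-R)\ge\mu_2,\qquad \mu_1\ge N_0(Y)\ge\mu_2 .
\]
So $\mu_1\ge\mu_2$ on $\{G_1>G_2\}$. By symmetry, $(G_1-G_2)(\mu_1-\mu_2)\ge0$ everywhere. But $G_1-G_2=-\Theta(\mu_1-\mu_2)$. Multiplying by $c$ and integrating gives $\mathcal E(\mu_1-\mu_2)\le0$. By Lemma \ref{pos}, $\mu_1=\mu_2$.

For an entropy solution, $\mu=N(X,T)$ satisfies (a) by (E1) and (b) by (E2).
\end{proof}

\subsection{The effective velocity}

By (E1), an entropy solution is Lipschitz from $\R^2$ to $\M$. So the moments $Q_n(P)=\int c^n\,N(P;dc)$ are Lipschitz. Call $P$ \emph{regular} if all $Q_n$ are differentiable at $P$. Almost every point is regular.

\begin{proposition}\label{elp}
At a regular point, $N$ has vague derivatives $\partial_XN=\rho\ge0$ and $\partial_TN=-v\rho$, with $\rho\in\M$ and $|v|\le V$. The function $v$ is the unique solution of \eqref{vel} in $L^\infty(\rho)$.
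\end{proposition}

\begin{proof}
The quotients $h^{-1}(N(P+h(\xi,\eta))-N(P))$ are bounded in $\M$, and their moments converge as $h\downarrow0$. By (R), they converge vaguely to a measure of the form $\xi\rho-\eta j$. This measure lies in $\M$ by lower semicontinuity of the norm. By (E1), $V\rho\pm j\ge0$. Thus $j=v\rho$ with $|v|\le V$. Put
\[
\gamma=1-\Theta\rho,\qquad \omega(c)=c-\Theta(v\rho)(c).
\]

Fix $\xi$, and let $w_h=h^{-1}(g(P+h(\xi,1))-g(P))$. By (E2) and Lemma \ref{kato}, $\Delta|w_h|\ge0$. The functions $w_h$ are locally bounded in $\mathbb H$, uniformly in $h$. By (R), they converge off the real axis to
\[
w=\xi-\re z^{-1}+2U_{(\xi-v)\rho}(z)-U_{(\xi-v)\rho}(-z).
\]
Hence $\Delta|w|\ge0$. By Lemma \ref{kato} again, for $\rho$-almost every $c$,
\[
\big(\xi\gamma(c)-\omega(c)\big)\big(\xi-v(c)\big)\ge0\qquad\text{for all }\xi\in\mathbb Q .
\]
Letting $\xi\to v(c)$ from both sides gives $\omega=v\gamma$, which is \eqref{vel}. It then follows that $\gamma\ge0$ $\rho$-almost everywhere.

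If $d$ is the difference of two bounded solutions of \eqref{vel}, then $\gamma d+\Theta(d\cdot\rho)=0$. Integrating against $c\,d(c)\rho(dc)$ gives $\int c\gamma d^2\rho(dc)+\mathcal E(d\cdot\rho)=0$. By Lemma \ref{pos}, $d=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

\noindent{\bf Step 1: reduction to multi-peakons.} By Proposition \ref{flow}, there are multi-peakon solutions with values in $\X_{2C_0K}$ that differ from $u^\e$ by at most $\e$ for $|x|+|t|\le\e^{-2}$. By Lemma \ref{local} and (R), replacing $u^\e$ by them changes neither the hypothesis nor the conclusions. So we assume that the $u^\e$ are multi-peakon solutions.

\medskip\noindent{\bf Step 2: compactness and (E1).} Put
\[
Q_n^\e(P)=\e\big(\tau_n(P/\e)-\tau_n(0)\big).
\]
By \eqref{lip}, $|Q_n^\e(P)-Q_n^\e(P')|\le C^n(\e+|P-P'|)$. So every sequence $\e\to0$ has a subsequence along which each $Q_n^\e$ converges locally uniformly to some $Q_n$.

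Let $X-X'\ge V|T-T'|$. By Lemma \ref{cone} and (R), the numbers $Q_n(P)-Q_n(P')$ are the moments of a vague limit of measures $\e\nu_{J_\e}$, with $\e|J_\e|\le2(X-X')$. This limit is a positive measure on a fixed interval $(0,c_*]$. By Lemma \ref{reg}, its norm is at most $C(X-X')$.

For any $P$, there is a point lying in this position relative to both $P$ and $0$. So the $Q_n(P)$ are the moments of a measure $N(P)\in\M$, which is unique by Weierstrass' theorem. The map $N$ satisfies (E1). By Lemma \ref{local} and (R), assertion (ii) holds along the subsequence. In particular, $N(X,0)=N_0(X)$.

\medskip\noindent{\bf Step 3: the inequality (E2).} Fix $P$ and $P'$. Let $\ell_\e$ and $S_\e$ be given by \eqref{ell} and Proposition \ref{sub} for $p=P/\e$ and $p'=P'/\e$. On a fixed small disc around $0$,
\[
\e\ell_\e(z)=X-X'-\re\sum_{n\ge1}\frac{z^n}n\big(Q_n^\e(P)-Q_n^\e(P')\big).
\]
There $\e\ell_\e$ converges to $X-X'+U_{N(P)-N(P')}$. The functions $\e\ell_\e$ are harmonic and locally uniformly bounded in the connected set $\Omega$. Hence the convergence holds throughout $\Omega$. By Proposition \ref{sub} and \eqref{g},
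\[
\e S_\e(z)\to|g(P;z)-g(P';z)|,\qquad z\in\mathbb H\setminus\R .
\]
The functions $\e S_\e$ are subharmonic and locally uniformly bounded above in $\mathbb H$. They do not tend to $-\infty$, so they are precompact in $L^1_{\rm loc}(\mathbb H)$ \cite[Theorem 4.1.9]{Ho}. Therefore $\Delta|g(P)-g(P')|\ge0$. By Lemma \ref{kato}, this is (E2).

\medskip\noindent{\bf Step 4: identification of the limit.} We have shown that $N$ is an entropy solution. By Proposition \ref{uniq}, it is the only one with data $N_0$. Hence the whole family converges, which proves (i) and (ii). Proposition \ref{elp} gives (iii). Equation \eqref{kin} is the identity $\partial_T\partial_XN=\partial_X\partial_TN$ in distributions.

\medskip\noindent{\bf Step 5: weak limits.} We have $\int_{-\infty}^xu^\e\,dy=2\tau_1(p)+O(1)$. By \eqref{DP}, the $t$-derivative of this integral is $-\frac12(u^\e)^2-\frac32(1-\partial_x^2)^{-1}(u^\e)^2$. Rescale and use $Q_1^\e\to Q_1$. This gives $U^\e(\cdot,T)\rightharpoonup2\partial_XQ_1(\cdot,T)$ and $(U^\e)^2\rightharpoonup-\partial_TQ_1$, which is (iv). \qed

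\section{Proofs of Corollary \ref{cor} and Theorem \ref{step}}\label{s6}

\subsection{Constant states}

Let $a>0$ and $c_a=\frac{3\sqrt3}2a$. For $0<c<c_a$, put
\[
k=2\sinh\Big(\frac13\arcosh\frac{c_a}c\Big),\qquad \rho^a=\frac{|dk|}{2\pi},\qquad v^a=a\Big(1+3\frac{1-k^2}{(1+k^2)^2}\Big).
\]
We set $\rho^a=0$ on $[c_a,\infty)$. For $c>c_a$, put
\[
s^a(c)=\frac{8c}{3\sqrt3}\cos^3\Big(\frac13\arccos\frac{c_a}c\Big).
\]
For $a=1$, the values of $v^a-a$ fill $[-\frac38,3)$ and those of $s^a-a$ fill $(3,\infty)$. These are the oscillatory range and the right-hand solitonic range of \cite{ZWF}.

\begin{lemma}\label{const}
For $u\equiv a$ we have $L^{-1}\nu_{(0,L]}\to\rho^a$, and $\rho^a\in\M$. The functions $\gamma^a=1-\Theta\rho^a$ and $\omega^a=c-\Theta(v^a\rho^a)$ vanish on $(0,c_a]$. On $(c_a,\infty)$ we have $\gamma^a>0$ and $\omega^a=s^a\gamma^a$, and $s^a$ increases strictly from $4a$. Finally,
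\begin{equation}\label{mom}
\int c\,d\rho^a=\frac a2,\quad \int c^2d\rho^a=\frac{3a^2}4,\quad \int cv^ad\rho^a=a^2,\quad \int c^2v^ad\rho^a=2a^3 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda(w)$ be the root of $\lambda-\lambda^3=w$ with $\lambda(0)=1$. It is holomorphic off $[w_0,\infty)$, where $w_0=\frac2{3\sqrt3}$. For $w>0$, the three roots are $\lambda=\lambda(w+i0)$, $-\Lambda$ and $\lambda_2=\Lambda-\lambda$, where $\Lambda=\lambda(-w)$. They satisfy $\lambda\lambda_2=\Lambda^2-1$. There are two cases.
\begin{itemize}
\item If $w=w_0\cosh3\phi$, then $\Lambda=\frac2{\sqrt3}\cosh\phi$, $\lambda=\frac\Lambda2-i\sinh\phi$ and $\lambda_2=\bar\lambda$.
\item If $w=w_0\cos3\phi$ with $0<\phi<\frac\pi6$, then $\Lambda=\frac2{\sqrt3}\cos\phi$ and $\lambda>\lambda_2>0$.
\end{itemize}
With $\lambda=\lambda(az)$, we claim that
\begin{equation}\label{rep}
\int\log(1-zc)\,d\rho^a=\lambda-1,\qquad \int\log(1-zc)\,v^ad\rho^a=a(\lambda-\lambda^{-1}).
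\end{equation}
At $z=1/c+i0$ with $c<c_a$, both sides have imaginary part $-k/2$ in the first identity and $-\frac a2\big(k+\frac{3k}{1+k^2}\big)$ in the second. All four functions are real for real $z<1/c_a$, vanish at $0$, and have imaginary parts $O(1+|z|^{1/3})$. Reflection and Liouville's theorem prove \eqref{rep}. Expansion at $z=0$ gives \eqref{mom}, and \eqref{abs} gives $\rho^a\in\M$.

By \eqref{jost} and atomic approximation, $e^LD_{(0,L]}(z)$ is the $(1,1)$ entry of $\exp L(H-\frac{az}2B)$. The eigenvalues of $H-\frac{az}2B$ are the three roots at $w=az$. So $L^{-1}\log D_{(0,L]}\to\lambda(az)-1$ uniformly near $z=0$. By (R), $L^{-1}\nu_{(0,L]}\to\rho^a$.

Now take $w=a/c$. The three roots have sum $0$, and their reciprocals have sum $1/w$. So \eqref{rep} gives
\[
\gamma^a=\re(\lambda-\lambda_2),\qquad \omega^a=a\Big(1+\frac1{\lambda\lambda_2}\Big)\gamma^a=\frac{a\Lambda^2}{\Lambda^2-1}\gamma^a .
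\]
For $c>c_a$, the last quotient equals $c\Lambda^3=s^a(c)$. It increases with $c$, because $\Lambda$ decreases.
\end{proof}

In particular, $v^a$ solves \eqref{vel} for $\rho=\rho^a$. For $a=0$ we set $c_0=0$, $\rho^0=0$, $\gamma^0=1$ and $s^0(c)=c$.

\subsection{Proof of Corollary \ref{cor}}

Suppose $u_\e\in\X_K$ and $u_\e(X/\e)\to f(X)$ in $L^1(I)$ for a bounded interval $I$. Approximate $f$ in $L^1$ by step functions, and use Lemmas \ref{local} and \ref{const}. The $n$-th moment of $\rho^a$ is a constant multiple of $a^n$, so we obtain
\begin{equation}\label{slow}
\e\nu_{I/\e}[u_\e]\to\int_I\rho^{f(X)}\,dX .
\end{equation}
Thus \eqref{H} holds in case (a), and Theorem \ref{main} applies.

In case (b), take $u^\e=u$ for all $\e$. By Lemma \ref{local}, \eqref{H} holds with $N_0(X)=X\rho_\pm$ for $\pm X\ge0$. Apply Theorem \ref{main} with $\e=1/t$ and $T=1$. By uniqueness, $N(\beta P)=\beta N(P)$ for $\beta>0$.

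For a stationary process, Lemma \ref{local} shows that $L^{-1}\tau_n((0,L])$ equals an average over consecutive blocks of length $L_0$, up to an error $O(C^n/L_0)+o(1)$. Birkhoff's theorem applies to this average. Letting $L_0\to\infty$ shows that all moments converge almost surely. The same holds on the left. \qed

\subsection{Proof of Theorem \ref{step}}

By \eqref{slow}, Corollary \ref{cor}(b) applies with $\rho_\pm=\rho^{a_\pm}$. This gives the weak convergence. Write $c_\pm=c_{a_\pm}$. For $\pm Y\ge0$ we have $N_0(Y)=Y\rho^{a_\pm}$ and $G_0(Y)=Y\gamma^{a_\pm}$.

We determine when $N(\xi,1)$ equals the measure
\[
\mu=(\xi-v^a)\rho^a,\qquad a\ge0 .
\]
For this measure, $G_\mu=0$ on $(0,c_a]$ and $G_\mu=(\xi-s^a)\gamma^a$ on $(c_a,\infty)$. Consider condition (b) of Proposition \ref{uniq} for $\pm Y\ge0$. The first factor vanishes below $\min(c_a,c_\pm)$, and the second vanishes above $\max(c_a,c_\pm)$. On the interval in between, the condition reads as follows.
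\[
\begin{array}{llll}
Y\ge0,\ a<a_+: & G_\mu\le0, & \text{that is,} & \xi\le4a;\\
Y\ge0,\ a>a_+: & \mu\le0, & \text{that is,} & \xi\le\inf_{(c_+,c_a)}v^a\quad(<4a);\\
Y\le0,\ a<a_-: & G_\mu\ge0, & \text{that is,} & \xi\ge s^a(c_-)\quad(>4a);\\
Y\le0,\ a>a_-: & \mu\ge0, & \text{that is,} & \xi\ge4a .
\end{array}
\]
If $a=a_\pm$, the corresponding condition is empty. As a function of $k$, the velocity $v^a$ decreases on $(0,\sqrt3)$ and increases afterwards. So for $a_->a_+$ we have $\inf_{(c_+,c_-)}v^{a_-}=\xi_-$, and also $s^{a_+}(c_-)=\xi_+$. Hence (b) holds exactly in the following cases:
\begin{equation}\label{cases}
\begin{array}{ll}
a_-<a_+: & a=a_-,\ \xi\le4a_-;\quad a_-<a=\xi/4<a_+;\quad a=a_+,\ \xi\ge4a_+;\\[2pt]
a_->a_+: & a=a_-,\ \xi\le\xi_-;\quad a=a_+,\ \xi\ge\xi_+ .
\end{array}
\end{equation}

Condition (a), namely $-R\rho^{a_-}\le\mu\le R\rho^{a_+}$, also holds in these cases. To check it, note that the density of $\rho^a$ is comparable to $c^{-4/3}(c_a-c)^{-1/2}$, and that $0\le4a-v^a\le{\rm const}\,(c_a-c)$. Therefore:
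\begin{itemize}
\item if $a=a_+$, then $0\le\mu\le R\rho^{a_+}$;
\item if $a<a_+$, then $\mu\le(4a-v^a)\rho^a\le R\rho^{a_+}$;
\item if $a=a_->a_+$, then $\mu\le0$ above $c_+$ and $\mu\le R\rho^{a_+}$ below $c_+$.
\end{itemize}
The lower bound holds because in each case either $a=a_-$ or $\mu\ge0$. By Proposition \ref{uniq}, $N(\xi,1)=\mu$ in all cases of \eqref{cases}. For $a_->a_+$, the two candidates differ on $(c_+,c_-)$, so their ranges of $\xi$ are disjoint. Thus $\xi_-<\xi_+$.

\medskip\noindent{\bf Strong convergence.} In the ranges \eqref{cases}, write $a=a(\xi)$. By \eqref{mom},
\[
Q_1(\xi,1)=\tfrac12\xi a-a^2,\qquad Q_2(\xi,1)=\tfrac34\xi a^2-2a^3 .
\]
The $a$-derivatives of both expressions vanish when $\xi=4a$. So $\partial_\xi Q_1=a/2$ and $\partial_\xi Q_2=\frac34a^2$ in each range. In particular, the weak limit is $a(\xi)$.

The kernel $\Gamma(x)\Gamma(-x)=\frac12e^{-|x|}-\frac14e^{-2|x|}$ has Fourier transform
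\[
\frac3{(1+\zeta^2)(4+\zeta^2)}\ge\frac3{4(1+\zeta^2)^2}.
\]
Hence, for every bounded interval $J$,
\[
\tau_2(J)\ge\tfrac34\big\|(1-\partial_x^2)^{-1}(1_Jm)\big\|_{L^2}^2\ge\tfrac34\int_Ju^2dx-C .
\]
Take $J=tI$, where $I$ is a bounded interval in one of the ranges. Theorem \ref{main}(ii) and (R) give $\limsup\int_Iu(\xi t,t)^2d\xi\le\int_Ia(\xi)^2d\xi$. Together with weak convergence, this gives convergence in $L^2(I)$.

\medskip\noindent{\bf Oscillations.} Let $a_->a_+$. Suppose that $u(\xi t,t)$ converges to some $f$ in $L^1(I)$ along a sequence $t\to\infty$, for an interval $I\subset(\xi_-,\xi_+)$. By \eqref{slow}, $\rho(\xi,1)=\rho^{f(\xi)}$ for almost every $\xi\in I$. Since $N$ is homogeneous, $(\xi,1)$ is a regular point for almost every $\xi$.

Fix $\xi\in I$ with both properties, and put $a=f(\xi)$. The uniqueness in Proposition \ref{elp} gives $v=v^a$. Euler's relation for homogeneous functions then gives $N(\xi,1)=(\xi-v^a)\rho^a$. This measure satisfies condition (b) by (E2), which contradicts \eqref{cases}. \qed

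\begin{thebibliography}{99}
\bibitem{DP} A. Degasperis, M. Procesi, Asymptotic integrability, in \emph{Symmetry and Perturbation Theory}, World Scientific, 1999, 23--37.
\bibitem{CL} A. Constantin, D. Lannes, The hydrodynamical relevance of the Camassa--Holm and Degasperis--Procesi equations, \emph{Arch. Ration. Mech. Anal.} 192 (2009), 165--186.
\bibitem{DHH} A. Degasperis, D. D. Holm, A. N. W. Hone, A new integrable equation with peakon solutions, \emph{Theor. Math. Phys.} 133 (2002), 1463--1474.
\bibitem{LS} H. Lundmark, J. Szmigielski, Degasperis--Procesi peakons and the discrete cubic string, \emph{Int. Math. Res. Pap.} 2005, 53--116; arXiv:nlin/0503036.
\bibitem{CIL} A. Constantin, R. I. Ivanov, J. Lenells, Inverse scattering transform for the Degasperis--Procesi equation, \emph{Nonlinearity} 23 (2010), 2559--2575.
\bibitem{BS} A. Boutet de Monvel, D. Shepelsky, A Riemann--Hilbert approach for the Degasperis--Procesi equation, \emph{Nonlinearity} 26 (2013), 2081--2107.
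\bibitem{ZWF} X. Zhou, Z. Wang, E. Fan, Soliton resolution and asymptotic stability of $N$-solitons to the Degasperis--Procesi equation on the line, arXiv:2212.01765.
\bibitem{WZF} Z. Wang, X. Zhou, E. Fan, The Cauchy problem for the Degasperis--Procesi equation: Painlev\'e asymptotics in transition zones, arXiv:2409.01505.
\bibitem{DJL} S. Deng, M. A. Johnson, S. Lafortune, Linear asymptotic stability of the smooth 1-solitons for the Degasperis--Procesi equation, arXiv:2604.03060.
\bibitem{Z} V. E. Zakharov, Kinetic equation for solitons, \emph{Sov. Phys. JETP} 33 (1971), 538--541.
\bibitem{El} G. A. El, The thermodynamic limit of the Whitham equations, \emph{Phys. Lett. A} 311 (2003), 374--383.
\bibitem{EK} G. A. El, A. M. Kamchatnov, Kinetic equation for a dense soliton gas, \emph{Phys. Rev. Lett.} 95 (2005), 204101.
\bibitem{CDY} O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Emergent hydrodynamics in integrable quantum systems out of equilibrium, \emph{Phys. Rev. X} 6 (2016), 041065.
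\bibitem{BCDF} B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents, \emph{Phys. Rev. Lett.} 117 (2016), 207201.
\bibitem{BDS} C. Boldrighini, R. L. Dobrushin, Yu. M. Sukhov, One-dimensional hard rod caricature of hydrodynamics, \emph{J. Stat. Phys.} 31 (1983), 577--616.
\bibitem{CSa} D. A. Croydon, M. Sasada, Generalized hydrodynamic limit for the box-ball system, \emph{Commun. Math. Phys.} 383 (2021), 427--463.
\bibitem{A} A. Aggarwal, Effective velocities in the Toda lattice, arXiv:2503.11407.
\bibitem{AN} A. Aggarwal, M. Nicoletti, Hydrodynamic limit of the Toda lattice, arXiv:2611.23805.
\bibitem{LL} P. D. Lax, C. D. Levermore, The small dispersion limit of the Korteweg--de Vries equation I--III, \emph{Commun. Pure Appl. Math.} 36 (1983).
\bibitem{GGJM} M. Girotti, T. Grava, R. Jenkins, K. T.-R. McLaughlin, Rigorous asymptotics of a KdV soliton gas, \emph{Commun. Math. Phys.} 384 (2021), 733--784.
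\bibitem{YGJ} D. Yan, X. Geng, M. Jia, Long-time asymptotics of a full Camassa--Holm soliton gas, arXiv:2606.10727.
\bibitem{Do} B. Doyon, Where solitons are in a KdV soliton gas, arXiv:2605.18093.
\bibitem{HD} F. H\"ubner, B. Doyon, Existence and uniqueness of solutions to the generalized hydrodynamics equation, arXiv:2411.04922.
\bibitem{GP} A. V. Gurevich, L. P. Pitaevskii, Nonstationary structure of a collisionless shock wave, \emph{Sov. Phys. JETP} 38 (1974), 291--297.
\bibitem{El2} G. A. El, Resolution of a shock in hyperbolic systems modified by weak dispersion, \emph{Chaos} 15 (2005), 037103.
\bibitem{CS} W. Craig, B. Simon, Subharmonicity of the Lyaponov index, \emph{Duke Math. J.} 50 (1983), 551--560.
\bibitem{DSY} B. Doyon, H. Spohn, T. Yoshimura, A geometric viewpoint on generalized hydrodynamics, \emph{Nucl. Phys. B} 926 (2018), 570--583.
\bibitem{KT} A. Kuijlaars, A. Tovbis, On minimal energy solutions to certain classes of integral equations related to soliton gases for integrable systems, \emph{Nonlinearity} 34 (2021), 7227--7254.
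\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\end{thebibliography}

\end{document}
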